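\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{result}{Result}
\swapnumbers
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{bcthm}[equation]{The Buser--Courtois Theorem}
\newtheorem{huber}[equation]{Huber's Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{nota}[equation]{Notation}
\newtheorem{notarem}[equation]{Notation and Remarks}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Finite Parts of the Spectrum of a Hyperbolic Surface]{Finite Parts of the Spectrum of a Hyperbolic Surface: A Counterexample to a Conjecture of Buser and Courtois}
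\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Buser and Courtois proved that the Laplace spectrum of a closed hyperbolic surface is determined by finitely many initial eigenvalues, whose number depends on the genus and on a lower bound $\eps$ for the injectivity radius. They conjectured that the number depends on the genus alone. We disprove this in every genus $g\geq 2$: the number is at least a constant times $g\log(1/\eps)$ for small $\eps$. In fact, for every $N$ there are $2^{\lfloor (g+1)/2\rfloor}$ mutually non-isospectral surfaces of genus $g$ whose first $N$ eigenvalues coincide.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed connected Riemannian manifold, and list the eigenvalues of its Laplacian on functions, with multiplicity, as $0=\lambda_0(X)<\lambda_1(X)\leq\lambda_2(X)\leq\cdots$. This list is the \emph{spectrum} $\Spec(X)$, and manifolds with the same list are called \emph{isospectral}. Inverse spectral problems usually take the whole list as given. Throughout, a \emph{hyperbolic surface} is closed, connected, of curvature $-1$ and, unless we say otherwise, orientable.

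For a class of metrics described by finitely many parameters, one expects a finite amount of spectral data to carry all the information. This has been confirmed in several forms:
\begin{itemize}
\item {\bf Initial lengths}: among hyperbolic surfaces with given genus and a given lower bound on the injectivity radius, an initial segment of the length spectrum determines the rest \cite{W1}, \cite[Ch.~10]{B}. Parlier \cite{P} gives a quantitative study.
\item {\bf Initial eigenvalues}: under the same hypotheses, an initial segment of the Laplace spectrum determines the rest \cite{BC}. See \cite{DW} for related results on other classes of metrics.
\item {\bf Eigenvalues in a window}: a compact symmetric space is determined up to finitely many possibilities by its dimension, a lower volume bound, and its eigenvalues in a bounded interval \cite{GS}.
\end{itemize}
We are concerned with the second statement, whose precise form is the following.

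\begin{bcthm}[\cite{BC}; see also {\cite[\S14.10]{B}}]\label{thm.bc}
For $g\geq2$ and $\eps>0$ there is an integer $m\geq 0$ with the following property. If $X$ and $X'$ are hyperbolic surfaces of genus $g$ with injectivity radii at least $\eps$, and if $\lambda_j(X)=\lambda_j(X')$ for $0\leq j\leq m$, then $X$ and $X'$ are isospectral.
\end{bcthm}

Let $m(g,\eps)$ be the least such integer. The proof of the theorem uses compactness, which fails as $\eps\to0$. Buser and Courtois nevertheless conjectured in 1990 that the integer can be chosen independently of $\eps$. Two questions thus present themselves:
\begin{enumerate}
\item For fixed $g$, does $m(g,\eps)$ remain bounded as $\eps\to0$?
\item If not, how many different spectra can begin with the same long initial segment?
\end{enumerate}

We answer the first question in the negative in Corollary~\ref{cor.m}.

\begin{result}
The conjecture of Buser and Courtois fails in every genus. For $g\geq2$ and $0<\eps\leq\frac12$,
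$$m(g,\eps)\geq N(g,\eps):=(g-1)\Big\lfloor\frac{\sqrt2}{\pi}\log\frac4\eps\Big\rfloor .$$
\end{result}

\noindent
We are not aware of any earlier lower bound for $m(g,\eps)$ that tends to infinity as $\eps\to0$. For the second question, we show that the number is at least exponential in the genus, even if the short closed geodesics are prescribed as well.

\begin{result}[Main Result, Theorem~\ref{thm.main}]
For $g\geq 2$ and $0<\eps\leq\frac12$ there are $2^{\lfloor(g+1)/2\rfloor}$ mutually non-isospectral hyperbolic surfaces of genus $g$ and injectivity radius $\eps$ that have exactly the same eigenvalues in $[0,1]$, counted with multiplicity. There are at least $N(g,\eps)$ such eigenvalues. The surfaces also have the same length spectrum below $2\log(4/\eps)$.
\end{result}

For lengths alone, examples of this kind are easy and well known: twisting along a very short geodesic changes only the lengths of very long ones. Eigenvalues are harder to control, since a twist can be expected to move all of the non-zero ones slightly. They are known to accumulate on $[\frac14,\infty)$ when a geodesic is pinched \cite{W2,JZ}, but accumulation gives only approximate agreement, and the conjecture concerns exact agreement.

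Our argument resembles the method of Gordon and Sutton \cite{GS}. They use Riemannian submersions with totally geodesic fibers to label eigenvalues by representations of a compact group. The trivial label gives the spectrum of the base, and the data that the base cannot see are recovered from finitely many eigenvalues with non-trivial labels. We apply a similar division of the spectrum to branched double coverings, and use it in the opposite direction. Our surfaces cover one base and differ by half twists along short geodesics. We keep every eigenvalue with non-trivial label above $1$, while the base places more and more eigenvalues below $1$.

Several ingredients are classical. Randol \cite{R} studied eigenvalues of coverings of hyperbolic surfaces through characters. The estimate that keeps the non-trivial label above $1$ is modeled on Selberg's observation that a character which is non-trivial on every cusp has no continuous spectrum. Our use of analytic length functions follows Wolpert \cite{W1}.

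We prove no upper bound for $m(g,\eps)$, and we do not know whether $\log(1/\eps)$ is its true order of growth for fixed $g$.

The paper is arranged as follows. Section~\ref{sec.est} contains two elementary eigenvalue estimates. In Section~\ref{sec.surf} we construct the surfaces and describe their short geodesics. The main theorem is proved in Section~\ref{sec.main}. In Section~\ref{sec.further} we show that no fixed number of eigenvalues detects orientability, and that the crowding of eigenvalues into $[0,1]$ is the only obstruction to the conjecture.

\section{Eigenvalue estimates on pentagons and collars}\label{sec.est}

All functions are real valued, $H^1$ is the usual Sobolev space, and boundary values are understood as traces.

\begin{notarem}\label{nota.pent}
Fix $0<a\leq\frac14$ and define $b>0$ by $\sinh^2b=\cosh a$.
\begin{enumerate}
\item[(i)] If $\sinh p\sinh q>1$, there is a unique convex right-angled hyperbolic pentagon having two consecutive sides of lengths $p$ and $q$. In any right-angled pentagon, the side disjoint from two consecutive sides of lengths $p,q$ has length $\operatorname{arccosh}(\sinh p\sinh q)$. See \cite[\S2.3]{B}.

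\item[(ii)] Let $P$ be the pentagon obtained with $p=q=b$. Call its sides $s,u,v,v',u'$ in cyclic order, where $v$ and $v'$ are the given sides of length $b$. Then $s$ has length $a$, and we call it the \emph{short side}. A reflection of $P$ exchanges $u$ with $u'$ and $v$ with $v'$. The area of $P$ is $\pi/2$.

\item[(iii)] The common length $w$ of $u$ and $u'$ satisfies $\sinh a\sinh w=\cosh b>\sqrt2$. Since $\sinh a<\sqrt2\,a$, we have $e^w>2\sinh w>2/a$. Therefore
\begin{equation}\label{eq.w}
w>\log\frac2a,\qquad 2w>1\geq 4a,\qquad 2b>2\operatorname{arcsinh}1>1\geq4a .
\end{equation}

\item[(iv)] Each side of $P$ is the common perpendicular of the lines containing its two neighbors. In particular, $v$ and $v'$ lie at distance $w$ from the line containing $s$. Hence $P$ contains every segment of length less than $w$ that leaves $s$ perpendicularly on the side of $P$.
\end{enumerate}
\end{notarem}

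The first estimate is uniform as $a\to0$, although $P$ becomes arbitrarily long.

\begin{lem}\label{lem.pent}
If $f\in H^1(P)$ vanishes on $u$ or vanishes on $u'$, then
$$\int_Pf^2\leq\frac9{10}\int_P|\nabla f|^2 .$$
\end{lem}

\begin{proof}
By symmetry we may assume that $f$ vanishes on $u$. Let $(x,r)$ be Fermi coordinates along the line $L$ containing $u$, so that the metric is $dr^2+\cosh^2r\,dx^2$. The pentagon is convex and lies between the perpendiculars to $L$ at the ends of $u$. It therefore has the form $\{x\in u,\ 0\leq r\leq h(x)\}$.

Distance to $L$ is a convex function, so its maximum on $P$ is attained at a vertex. The vertices $s\cap u'$ and $v\cap v'$ are at distances $a$ and $b$ from $L$. The vertex $v'\cap u'$ is reached by leaving $L$ perpendicularly along $v$ and then turning through a right angle along $v'$. Its distance $d$ from $L$ thus satisfies $\sinh d=\sinh b\cosh b$, and $d>b>a$. Since $\cosh a<1.04$, we obtain
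$$\sinh h(x)\leq\sinh d=\sqrt{\cosh a\,(1+\cosh a)}<\tfrac32 .$$

Put $D(x)=\int_0^{h(x)}(\partial_rf)^2\cosh r\,dr$. For almost every $x$, the Cauchy--Schwarz inequality gives
$$f(x,r)^2\leq D(x)\int_0^r\frac{dr'}{\cosh r'}=D(x)\arctan(\sinh r).$$
Multiply by $\cosh r$, integrate, and substitute $y=\sinh r$:
$$\int_0^{h(x)}f^2\cosh r\,dr\leq D(x)\int_0^{3/2}\arctan y\,dy .$$
The last integral equals $\frac32\arctan\frac32-\frac12\log\frac{13}4=0.884\ldots$. Integration over $x$ completes the proof.
\end{proof}

\begin{dfn}
A \emph{collar of half-width} $W$ is a cylinder $(-W,W)\times\R/\ell\Z$ with metric $dr^2+\cosh^2r\,dx^2$. Its \emph{core} is the closed geodesic $r=0$.
\end{dfn}

\begin{lem}\label{lem.collar}
If a hyperbolic surface, orientable or not, contains $n$ disjoint embedded collars of half-width $W$, then it has at least $n\lfloor\sqrt2\,W/\pi\rfloor$ eigenvalues in $[0,1]$.
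\end{lem}

\begin{proof}
Let $J=\lfloor\sqrt2\,W/\pi\rfloor$, and let $\phi$ be a linear combination of the functions $\sin\big(j\pi(r+W)/2W\big)$, $1\leq j\leq J$. On $(-W,W)$ we have
$$\int\phi'^2\,dr\leq\Big(\frac{J\pi}{2W}\Big)^2\int\phi^2\,dr\leq\frac12\int\phi^2\,dr .$$
Set $f=\phi/\sqrt{\cosh r}$ on one collar and $f=0$ elsewhere. Integration by parts gives
$$\int f'^2\cosh r\,dr=\int\Big(\phi'^2+\Big(\frac14+\frac1{4\cosh^2r}\Big)\phi^2\Big)dr\leq\int\phi^2\,dr=\int f^2\cosh r\,dr .$$
The $n$ collars thus provide an $nJ$-dimensional subspace of $H^1$ on which the Rayleigh quotient is at most $1$. The min-max principle gives the result.
\end{proof}

\section{The surfaces}\label{sec.surf}

Fix $g\geq2$, and put $n=g-1$ and $k=\lfloor n/2\rfloor$. We first assemble $2n$ copies of $P$ into a surface with corners, and then glue four copies of that surface along their boundaries.

\begin{notarem}\label{nota.blocks}\text{}
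\begin{enumerate}
\item[(i)] Reflecting $P$ in $v$ and $v'$ produces a right-angled octagon made of four pentagons. Reflecting $P$ in $v'$ alone produces a right-angled hexagon made of two pentagons. We call these polygons \emph{blocks} and orient them. The copies of $s$ are their \emph{short sides}.

\item[(ii)] We color the remaining sides of a block. Copies of $u$ receive color $1$, and copies of $u'$ receive color $2$. In the hexagon, the side formed by the two copies of $v$ also receives color $2$. Each short side then joins sides of different colors, and two colored sides that meet have different colors.

\item[(iii)] A short side has \emph{type} $12$ or $21$ according to the colors that precede and follow it along the oriented boundary. The octagon has two short sides of each type, and the hexagon has one of each. A side of type $12$ can be glued to a side of type $21$ by a unique isometry that matches the colors at the endpoints. This gluing respects the orientations of the blocks.

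\item[(iv)] Take $k$ octagons and, if $n$ is odd, one hexagon. Arrange the blocks in a cycle, and glue a side of type $12$ of each block to a side of type $21$ of the next. (If there is only one block, it is glued to itself.) Then glue the two remaining short sides of each octagon to each other. The result is a connected oriented surface $A$ made of $2n$ pentagons. Its boundary consists of colored geodesic arcs, with right angles where the color changes.

\item[(v)] The glued short sides form a set $E$ of $n$ \emph{seams} in $A$. Let $E_0\subset E$ consist of one seam from the cycle and the $k$ seams formed in the last step. Then
$$|E_0|=k+1=\lfloor(g+1)/2\rfloor ,$$
and the surface $A_0$ obtained by cutting $A$ along the seams in $E_0$ is connected.
\end{enumerate}
\end{notarem}

\begin{dfn}\label{def.tilde}
Let $\Gamma=\{1,\gamma_1,\gamma_2,\rho\}\cong\Z_2\times\Z_2$, where $\rho=\gamma_1\gamma_2$. If $B$ is a block, $A_0$ or $A$, let $\wt B$ be the quotient of $\Gamma\times B$ by the identifications
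$$(\gamma,x)\sim(\gamma\gamma_i,x)\qquad\text{for $x$ on a side of color $i$}.$$
The group $\Gamma$ acts isometrically on $\wt B$ through the first factor.
\end{dfn}

Four right angles fit together at each corner where the color changes. Thus $\wt B$ is a smooth surface of curvature $-1$ with geodesic, possibly empty, boundary. It is connected because both colors occur. It is oriented by giving the sheets $1,\rho$ the orientation of $B$ and the sheets $\gamma_1,\gamma_2$ the opposite one.

Over each short side or seam lies one closed geodesic of length $4a$, passing in turn through the sheets $1,\gamma_1,\rho,\gamma_2$. The elements $\gamma_1$ and $\gamma_2$ act on this geodesic by reflections, and \emph{$\rho$ acts on it by the half turn}. We write $c_e\subset\wt A$ for the geodesic over the seam $e\in E$.

\begin{dfn}\label{def.X}
For $t\in\R^{E_0}$, let $X(t)$ be obtained from $\wt A$ by a Fenchel--Nielsen twist through the distance $2a\,t_e$ along $c_e$, for each $e\in E_0$.
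\end{dfn}

Thus $X(0)=\wt A$. Adding $1$ to $t_e$ is a half twist, and adding $2$ does not change the isometry class. For every $t$, cutting $X(t)$ along all the $c_e$, $e\in E$, gives the same collection of surfaces $\wt B$, one for each block $B$.

\begin{prop}\label{prop.geom}
For every $t\in\R^{E_0}$:
\begin{enumerate}
\item $X(t)$ is a hyperbolic surface of genus $g$, on which $\rho$ acts as an isometric involution.
\item The $n$ geodesics $c_e$ are the cores of disjoint embedded collars of half-width $w$.
\item The length spectrum of $X(t)$ below $2w$ does not depend on $t$.
\item The injectivity radius of $X(t)$ is $2a$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The surface is closed, connected and oriented, and its area is $4\cdot2n\cdot\frac\pi2=4\pi(g-1)$. The half turn of $c_e$ commutes with every rotation of $c_e$, so the action of $\rho$ survives the twisting.

(2) This follows from \ref{nota.pent}(iv), because each pentagon has only one short side.

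(3) A geodesic that crosses some $c_e$ transversally runs through the entire collar, so its length is at least $2w$. Every other closed geodesic is an iterate of some $c_e$ or lies in the interior of some $\wt B$. These geodesics do not depend on $t$.

(4) We must show that the shortest closed geodesic has length $4a$. By \eqref{eq.w} and the proof of (3), it suffices to show that a closed geodesic $c$ in the interior of $\wt B$ has length at least $2b$.

The surface $\wt B$ is tiled by copies of $P$, and adjacent tiles are mirror images. There is therefore a length-preserving folding map $\varphi:\wt B\to P$, and $\varphi(c)$ misses $s$. Develop $c$ into the hyperbolic plane, starting in the tile $P$. It unrolls to the axis of a hyperbolic isometry $h$, which is a product of reflections in sides of $P$ that $\varphi(c)$ meets.

The distance from $u$ to $v'$ is $b$, as is the distance from $u'$ to $v$. If the closed curve $\varphi(c)$ meets both sides in one of these pairs, its length is at least $2b$. Otherwise, all the sides it meets belong to one of the sets
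$$\{u,v\},\qquad\{v,v'\},\qquad\{v',u'\},\qquad\{u,u'\}.$$
In the first three cases the two reflections generate a finite group, which cannot contain $h$. In the last case the axis of $h$ is the common perpendicular of $u$ and $u'$, namely the line containing $s$. This is impossible, since the axis meets $P$ and $\varphi(c)$ misses $s$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec.main}

Let $S=\{0,1\}^{E_0}\subset\R^{E_0}$, so that $|S|=2^{\lfloor(g+1)/2\rfloor}$. The main theorem can now be stated in full.

\begin{thm}\label{thm.main}
Let $g\geq2$, $0<\eps\leq\frac12$ and $a=\eps/2$. For every $t\in\R^{E_0}$, the surfaces $X(t+\sigma)$, $\sigma\in S$, satisfy:
\begin{enumerate}
\item They have genus $g$ and injectivity radius $\eps$.
\item They have the same length spectrum below $2\log(4/\eps)$.
\item They have the same eigenvalues in $[0,1]$, with multiplicity, and the number of these is at least $N(g,\eps)$.
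\end{enumerate}
For almost every $t$, no two of these surfaces are isospectral.
\end{thm}

\begin{cor}\label{cor.m}
For $g\geq2$ and $0<\eps\leq\frac12$ we have $m(g,\eps)\geq N(g,\eps)$. In particular, $m(g,\eps)\to\infty$ as $\eps\to0$.
\end{cor}

\begin{proof}
The theorem provides non-isospectral surfaces of genus $g$ and injectivity radius $\eps$ whose eigenvalues $\lambda_j$ agree for all $j<N(g,\eps)$.
\end{proof}

\begin{nota}
Functions on $X(t)$ split into a part that is even under $\rho$ and a part that is odd, and the Laplacian preserves the splitting. Accordingly we write
$$\Spec(X(t))=\Spec^+(t)\sqcup\Spec^-(t),$$
where $\sqcup$ denotes the union of multisets. Here $\Spec^+(t)$ is the spectrum of the base orbifold $X(t)/\langle\rho\rangle$.
\end{nota}

\begin{lem}\label{lem.even}
$\Spec^+(t+\sigma)=\Spec^+(t)$ for all $t\in\R^{E_0}$ and $\sigma\in S$.
\end{lem}

\begin{proof}
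A function in $H^1(X(t))$ is a function in $H^1(\wt A_0)$ whose traces on the two copies of $c_e$ correspond under the gluing, for each $e\in E_0$. The trace of an even function is invariant under the half turn. For even functions, the conditions defined by $t$ and by $t+\sigma$ are therefore identical. The two eigenvalue problems have the same form domain, the same $L^2$ norm and the same Dirichlet integral.
\end{proof}

\begin{lem}\label{lem.odd}
$\Spec^-(t)\subset[\frac{10}9,\infty)$ for all $t\in\R^{E_0}$.
\end{lem}

\begin{proof}
Let $f\in H^1(X(t))$ be odd, and restrict it to one of the pieces $\wt B$, where $B$ is a block. The whole group $\Gamma$ acts on this piece. There we write $f=f_1+f_2$, with
$$f_1=\tfrac12(f-f\circ\gamma_1),\qquad f_2=\tfrac12(f+f\circ\gamma_1).$$
The summands are orthogonal both in $L^2(\wt B)$ and for the Dirichlet integral. Clearly $f_1$ is odd under $\gamma_1$. Since $f_2$ is even under $\gamma_1$ and odd under $\rho$, it is odd under $\gamma_2$.

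The element $\gamma_i$ fixes the sides of color $i$ pointwise, so $f_i$ vanishes on them. In every pentagon of $\wt B$, then, $f_1$ vanishes on $u$ and $f_2$ vanishes on $u'$. Apply Lemma~\ref{lem.pent} to both functions and sum over all pentagons and all pieces. This gives $\int f^2\leq\frac9{10}\int|\nabla f|^2$ on $X(t)$.
\end{proof}

To see that a half twist does change the spectrum, we use the larger symmetry group that is present when $t\in S$.

\begin{notarem}\label{nota.char}
For $e\in E_0$, a point $x$ of the seam $e$ gives two points $x^+,x^-$ of $A_0$. Given $\tau\in\Gamma^{E_0}$, let $Y(\tau)$ be obtained from $\wt A_0$ by the identifications
$$(\gamma,x^+)\sim(\gamma\tau_e,x^-),\qquad x\in e,\ e\in E_0 .$$
As $\Gamma$ is abelian, these are isometries between boundary geodesics that commute with $\Gamma$. Hence $Y(\tau)$ is a possibly non-orientable hyperbolic surface on which $\Gamma$ acts. If $\sigma\in S$ and $\tau_e=\rho^{\sigma_e}$, then $Y(\tau)=X(\sigma)$.

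Let $\chi:\Gamma\to\{\pm1\}$ be a character. A function in $H^1(Y(\tau))$ that transforms according to $\chi$ has the form $(\gamma,x)\mapsto\chi(\gamma)f(x)$, where $f\in H^1(A_0)$ is subject to exactly the following conditions:
\begin{enumerate}
\item[(a)] $f=0$ on the sides of color $i$ whenever $\chi(\gamma_i)=-1$;
\item[(b)] $f(x^+)=\chi(\tau_e)f(x^-)$ along each $e\in E_0$.
\end{enumerate}
Let $\Sigma(\chi,\tau)$ be the spectrum of the Dirichlet integral on this space of functions $f$. Then $\Spec(Y(\tau))=\bigsqcup_\chi\Sigma(\chi,\tau)$. We write $\mathbf 1$ for the element of $\Gamma^{E_0}$ with all entries equal to $1$.
\end{notarem}

\begin{lem}\label{lem.ground}
If $\chi(\tau_e)=-1$ for some $e\in E_0$, then
$$\min\Sigma(\chi,\tau)>\min\Sigma(\chi,\mathbf 1).$$
\end{lem}

\begin{proof}
Let $f$ be an eigenfunction for $\lambda=\min\Sigma(\chi,\tau)$. It comes from a smooth function on $Y(\tau)$, so it is continuous on $A_0$. The function $|f|$ satisfies (a) and (b) with $\mathbf 1$ in place of $\tau$, and it has the same Rayleigh quotient as $f$. Thus $\lambda\geq\min\Sigma(\chi,\mathbf 1)$.

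Suppose that equality holds. Then $|f|$ is a minimizer for the second problem. It descends to $A$ and is a non-negative, non-zero solution of the eigenvalue equation in the interior of $A$. By the strong maximum principle, it is positive there, including at the interior points of the seams. Consequently $f$ has no zero on the preimage in $A_0$ of the interior of $A$. This preimage is connected by \ref{nota.blocks}(v), so $f$ has constant sign on it. This contradicts $f(x^+)=-f(x^-)$ along $e$.
\end{proof}

\begin{prop}\label{prop.differ}
If $\sigma\in S$ and $\sigma\neq0$, then $X(\sigma)$ and $X(0)$ are not isospectral.
\end{prop}

\begin{proof}
Let $\tau_e=\rho^{\sigma_e}$, and let $\chi_1,\chi_2$ be the two characters that take the value $-1$ at $\rho$. Then
$$\Spec^-(\sigma)=\Sigma(\chi_1,\tau)\sqcup\Sigma(\chi_2,\tau),\qquad
\Spec^-(0)=\Sigma(\chi_1,\mathbf 1)\sqcup\Sigma(\chi_2,\mathbf 1).$$
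By Lemma~\ref{lem.ground}, the number $\mu=\min\Spec^-(0)$ does not occur in $\Spec^-(\sigma)$. By Lemma~\ref{lem.even}, it has the same multiplicity in $\Spec^+(0)$ as in $\Spec^+(\sigma)$. Its multiplicity in $\Spec(X(0))$ is therefore larger than its multiplicity in $\Spec(X(\sigma))$.
\end{proof}

Corollary~\ref{cor.m} already follows from the results up to this point, applied to the pair $X(0)$, $X(\sigma)$. To separate all $|S|$ spectra at once, we need the following classical theorem.

\begin{huber}[\cite{H}; see {\cite[\S9.2]{B}}]\label{thm.huber}
Two hyperbolic surfaces are isospectral if and only if they have the same lengths of closed geodesics, counted with multiplicity.
\end{huber}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Since $2/a=4/\eps$, statements (1) and (2) follow from Proposition~\ref{prop.geom} and \eqref{eq.w}. By Lemma~\ref{lem.odd}, the eigenvalues of $X(t+\sigma)$ in $[0,1]$ are those of $\Spec^+(t+\sigma)$ in $[0,1]$. By Lemma~\ref{lem.even}, they do not depend on $\sigma$. Proposition~\ref{prop.geom}(2), Lemma~\ref{lem.collar} and \eqref{eq.w} show that there are at least $n\lfloor\sqrt2\,w/\pi\rfloor\geq N(g,\eps)$ of them. This proves (3).

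For the last assertion, regard the $X(t)$ as marked surfaces. The $t_e$ are, up to scale, Fenchel--Nielsen twist coordinates. Hence, for each non-trivial free homotopy class $c$, the length $L_c(t)$ of its geodesic is a real analytic function on $\R^{E_0}$ \cite[\S6.3]{B}. Consider the countably many analytic functions
$$t\longmapsto L_c(t+\sigma)-L_{c'}(t+\sigma'),\qquad\sigma,\sigma'\in S .$$
Let $Z$ be the union of the zero sets of those that do not vanish identically. Then $Z$ has measure zero.

Let $t\notin Z$, and suppose that $X(t+\sigma)$ and $X(t+\sigma')$ are isospectral with $\sigma\neq\sigma'$. Huber's Theorem gives a bijection $c\mapsto c'$ of free homotopy classes with $L_c(t+\sigma)=L_{c'}(t+\sigma')$ for all $c$. By the choice of $Z$, these equalities hold identically in $t$. Evaluating them at $-\sigma$, we find that $X(0)$ and $X(\sigma'-\sigma)$ have the same length spectrum, and so are isospectral. But $X(\sigma'-\sigma)$ is isometric to $X(\sigma'')$, where $\sigma''\in S\setminus\{0\}$ is the reduction of $\sigma'-\sigma$ modulo $2$. This contradicts Proposition~\ref{prop.differ}.
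\end{proof}

\section{Orientability and a uniform version of the Buser--Courtois Theorem}\label{sec.further}

Doyle and Rossetti \cite{DR} proved that isospectral hyperbolic surfaces, orientable or not, have the same numbers of orientation-preserving and of orientation-reversing closed geodesics of each length. In particular, the whole spectrum determines whether a hyperbolic surface is orientable. No number of eigenvalues depending only on the area can do this.

\begin{prop}\label{prop.orient}
For every $g\geq2$ and every $N$, there are an orientable and a non-orientable hyperbolic surface, both of area $4\pi(g-1)$, whose first $N$ eigenvalues coincide.
\end{prop}

\begin{proof}
In \ref{nota.char}, take $\tau_e=\gamma_1$ for one $e\in E_0$ and $\tau_e=1$ for the others. The surface $\wt A_0$ is connected and oriented, and $\gamma_1$ reverses its orientation. Hence $Y(\tau)$ is non-orientable, whereas $Y(\mathbf 1)=X(0)$ is orientable.

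For the trivial character, conditions (a) and (b) are the same for the two surfaces. For any other character, (a) forces $f$ to vanish on $u$ or on $u'$ in every pentagon. By Lemma~\ref{lem.pent}, such a character contributes no eigenvalue in $[0,1]$ to either surface. The two surfaces therefore have the same eigenvalues in $[0,1]$. By Theorem~\ref{thm.main}(3), their number exceeds $N$ when $a$ is small.
\end{proof}

Finally, the hypothesis on the injectivity radius in Theorem~\ref{thm.bc} can be exchanged for a bound on the number of eigenvalues in $[0,1]$. Thus every sequence of counterexamples to the conjecture must share this feature of ours.

\begin{prop}\label{prop.uniform}
For $g\geq2$ and $p\geq1$ there is an integer $m'$ with the following property. If $X$ and $X'$ are hyperbolic surfaces of genus $g$ with $\lambda_p(X)>1$ and $\lambda_j(X)=\lambda_j(X')$ for $0\leq j\leq m'$, then $X$ and $X'$ are isospectral.
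\end{prop}

\begin{proof}
Define $\eps_p$ by $\sinh\eps_p\cdot\sinh\big(\pi(p+1)/\sqrt2\big)=1$, and let $m'=\max\{p,m(g,\eps_p)\}$. Both surfaces then have at most $p$ eigenvalues in $[0,1]$. Let $\delta$ be the injectivity radius of either one. By the collar theorem \cite[\S4.1]{B}, its shortest closed geodesic is the core of an embedded collar of half-width $W$, where $\sinh W\sinh\delta=1$. Lemma~\ref{lem.collar} gives $W<\pi(p+1)/\sqrt2$, so $\delta>\eps_p$. Theorem~\ref{thm.bc} now applies.
\end{proof}

\begin{rem}
In our examples the spectra differ above $1$. In view of the result of \cite{GS} on symmetric spaces, a natural replacement for the conjecture would bound the size of the eigenvalues used, and not their number. Is there a constant $\Lambda(g)$ such that hyperbolic surfaces of genus $g$ with the same eigenvalues in $[0,\Lambda(g)]$ are isospectral? Lemmas~\ref{lem.even} and~\ref{lem.odd} and Proposition~\ref{prop.differ} show that any such constant is at least $10/9$. We do not know whether one exists.
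\end{rem}

\end{document}
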